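\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,dsfont,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\EE{\mathcal{E}}
\def\DD{\mathcal{D}}
\def\NN{\mathcal{N}}
\def\eps{\varepsilon}
\def\ind{{\mathds 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sampling independent sets in random graphs]{Sampling independent sets in random graphs\\ up to the shattering threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Glauber dynamics for the hard-core model mixes in polynomial time on the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ and on the random $d$-regular graph for all fugacities $\lambda\le c/\ln^2 d$. As a corollary, a nearly uniform independent set of any given size up to $(1-o_d(1))\,n\ln d/d$ can be sampled in polynomial time. To first order in $d$, this is the size at which independent sets shatter and local dynamics becomes exponentially slow.

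The best earlier ranges known to us are $\lambda=O(d^{-1/2})$ for regular graphs, which reaches half of this size, and $\lambda=O(1/d)$ for $G(n,d/n)$.

The proof adapts the regularization of random matrices by zeroing out heavy rows and columns, as developed by Feige and Ofek, by Le, Levina and Vershynin, and by Rebrova. We regularize the graph of free vertices separately in every state of the chain, and show that the dynamics compensates for the deleted rows.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How large can an independent set of a sparse random graph be if we want to \emph{sample} it efficiently? Let $G$ be the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ or a uniformly random $d$-regular graph on $n$ vertices, where $d$ is a large constant. The largest independent set has about $2n\ln d/d$ vertices \cite{Frieze,FL}, and the greedy algorithm finds one of size about $n\ln d/d$. No polynomial algorithm is known to improve on this by a constant factor, and local algorithms cannot do so \cite{GS,RVir}. Coja-Oghlan and Efthymiou \cite{CE} showed that in sparse Erd\H{o}s--R\'enyi graphs the independent sets of size between $(1+\eps)n\ln d/d$ and $(2-\eps)n\ln d/d$ \emph{shatter} into many well separated clusters, and that the Metropolis process for sampling them needs exponential time. So $n\ln d/d$ is the natural target for a sampling algorithm.

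The standard tool for sampling is the \emph{hard-core model} with fugacity $\lambda>0$. This is the probability measure
$$
\mu_\lambda(S)=\lambda^{|S|}/Z(\lambda)
$$
on the independent sets $S$ of $G$. A step of \emph{Glauber dynamics} picks a uniform vertex $v$ and removes it from $S$ if it is there. Then, if $v$ has no neighbor in $S$, it adds $v$ with probability $\lambda/(1+\lambda)$. On our random graphs, for $1/d\ll\lambda\le1$, a typical $S$ has about $n\ln(\lambda d)/d$ vertices. Reaching the shattering threshold thus means reaching $\lambda=d^{-o(1)}$.

On general graphs of maximum degree $d$, sampling is tractable below the tree uniqueness threshold $\lambda_c(d)\approx e/d$ and hard above it \cite{Weitz,CLV,Sly,SS}. For $G(n,d/n)$, polynomial mixing is known up to the corresponding threshold, again about $e/d$ (see \cite{BGGS,EF}). For random regular graphs, Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ} went beyond uniqueness. They showed that rapid mixing holds when $\lambda$ is smaller than about $1/|\lambda_{\min}(A)|$, where $A$ is the adjacency matrix. A short proof by a Bochner identity was given in \cite{GJMPPS}. Since $|\lambda_{\min}(A)|\approx2\sqrt d$, this covers $\lambda=O(d^{-1/2})$, that is, sets of size up to about $\frac12 n\ln d/d$. On $G(n,d/n)$ the least eigenvalue is not even bounded in $n$.

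\bigskip

This leaves the following question: \emph{does Glauber dynamics mix rapidly all the way up to the shattering threshold?} We show that it does, to first order in $d$, in both models. Below, $t_{\rm mix}(\eps)$ is the number of steps needed to get within total variation distance $\eps\in(0,1/2)$ of $\mu_\lambda$ from the worst initial state.

\begin{theorem}[Rapid mixing]\label{main}
There are absolute constants $c,C,d_0>0$ with the following property. Fix $d\ge d_0$ and let $\lambda_0=c/\ln^2d$. Let $G$ be either $G(n,d/n)$ or a uniformly random $d$-regular graph. Then, with probability tending to $1$ as $n\to\infty$:
\begin{enumerate}[(i)]
\item for every $\lambda\in(0,\lambda_0]$, Glauber dynamics has spectral gap at least $1/(5n)$, and
$$
t_{\rm mix}(\eps)\le\big\lceil 5n\big(n\ln(2/\lambda)+\ln(1/\eps)\big)\big\rceil;
$$
\item in the regular case, $t_{\rm mix}(\eps)\le C(d,\lambda)\,n\ln(n/\eps)$ for the same $\lambda$;
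\item at $\lambda=\lambda_0$ we have $\Var|S|\le4n$ and
\begin{equation}\label{kmax}
\E|S|\ge k_{\max}:=(\ln d-3\ln\ln d-C)\,\frac nd .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem determines the threshold in terms of the size of the independent set, up to a factor $1+o_d(1)$. It does not determine the exact critical fugacity; see Section~\ref{sec:disc}.
\end{remark}

The size of the sample can also be prescribed exactly, by the following rejection procedure.

\medskip
\begin{center}
\begin{tabular}{l}
\hline
\textbf{Algorithm 1: Sampling an independent set of size $k$}\\ \hline
\textbf{Input}: graph $G$, fugacity $\lambda_0$, size $k$, accuracy $\eps\in(0,1/2)$\\
\textbf{Output}: an independent set of size $k$, or failure\\ \hline
\textbf{1.} Set $R=\lceil n^2\ln(2/\eps)\rceil$ and $T=\lceil5n(n+\ln(2R/\eps))\rceil$;\\
\textbf{2.} Repeat at most $R$ times, independently:\\
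\quad\textbf{2a.} Pick $j$ uniformly from $\{0,1,\dots,\lceil2n\ln n\rceil\}$;\\
\quad\textbf{2b.} Run $T$ steps of Glauber dynamics from the empty set\\
\qquad\;\, with fugacity $\lambda_j=\lambda_0(1+1/n)^{-j}$;\\
\quad\textbf{2c.} If the final set has size $k$, return it and stop;\\
\textbf{3.} Report failure.\\ \hline
\end{tabular}
\end{center}
\medskip

\begin{corollary}[Sampling with a prescribed size]\label{cor}
In the setting of Theorem~\ref{main}, with probability tending to $1$ the following holds for all integers $1\le k\le k_{\max}$ and all $\eps\in(0,1/2)$. The output of Algorithm~1 is within total variation distance $\eps$ of a uniformly random independent set of $G$ of size $k$.
\end{corollary}

Our approach comes from the regularization of random matrices. Feige and Ofek \cite{FO} restored the optimal spectral bound for a sparse random graph by deleting its vertices of high degree, and Le, Levina and Vershynin \cite{LLV} allowed more general modifications. Rebrova \cite{Reb} treated heavy-tailed i.i.d.\ matrices, for which a non-constructive regularization had been found in \cite{RV}. She showed that once the rows and columns of large $L_2$-norm are zeroed out, the operator norm is nearly as small as the norms of the remaining ones. She also observed that it does not matter which rows and columns are removed to achieve this, because her estimate survives a union bound over all choices.

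It is this uniformity that we exploit. We need it for a much more drastic deletion, in which only a fraction $(\ln d)^{O(1)}/d$ of the vertices may remain. Let $J$ be the all-ones matrix, and write $M_U$ for the principal submatrix of $M$ indexed by $U$.

\begin{theorem}[Uniform regularization]\label{reg}
Let $G$ be as in Theorem~\ref{main}, with adjacency matrix $A$. With probability tending to $1$, for every $D\ge\ln d$ and every vertex set $U$ such that $G[U]$ has maximum degree at most $D$,
$$
\Big\|\Big(A-\frac dnJ\Big)_U\Big\|\le C_0\sqrt{D\ln d}.
$$
In particular, $\lambda_{\min}(A_U)\ge-C_0\sqrt{D\ln d}$. Here $C_0$ is an absolute constant.
\end{theorem}

To see the connection with sampling, call a vertex \emph{free} if it can be added to the current independent set. The Bochner identity involves $A$ only through its restriction to the free vertices. In a typical state the graph of free vertices has degrees of order $D=(\ln d)/\lambda$, but in some states it is all of $G$. So we delete the free vertices with more than $CD$ free neighbors. By Theorem~\ref{reg}, the remainder has least eigenvalue at least $-C\ln d/\sqrt\lambda$, which is harmless when $\lambda\le c/\ln^2d$.

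We cannot change the graph that we sample from, so the deleted rows have to be accounted for. A heavy row is short-lived: a free vertex with $m$ free neighbors gets blocked at rate $\lambda m$. We express this as a Hardy-type inequality, which bounds the contribution of the heavy rows by the sum of squares that is usually dropped from the Bochner identity. This is the main new step. For other mixing results that tolerate large degrees, by different methods, see \cite{EHSV} for the hard-core model on trees and \cite{LMRW} for sparse Ising models.

\subsection{Notations and structure of the paper}

The letters $c,C,C_0,\dots$ stand for positive absolute constants, and $a\lesssim b$ means $a\le Cb$. Dependence on other parameters is shown explicitly. We always assume that $d$ is larger than a suitable absolute constant and that $n$ is large in terms of $d$ (with $dn$ even in the regular case). ``With high probability'' means with probability tending to $1$ as $n\to\infty$. The operator norm is $\|\cdot\|$. The neighborhood of a vertex $v$ is $N(v)$, and $N[v]=N(v)\cup\{v\}$. We write $S+v$ and $S-v$ for $S\cup\{v\}$ and $S\setminus\{v\}$.

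Section~\ref{sec:aux} collects the facts about random graphs and proves Theorem~\ref{reg}. Section~\ref{sec:dyn} proves Proposition~\ref{criterion}, a deterministic criterion for a spectral gap. These are combined in Section~\ref{sec:main} to prove Theorem~\ref{main}. Corollary~\ref{cor} is proved in Section~\ref{sec:cor}, and Section~\ref{sec:disc} discusses what remains open.

\section{Auxiliary results for sparse random graphs}\label{sec:aux}

In this section $G$ is either of the two random graphs, and $M:=A-\frac dnJ$.

\subsection{Small subgraphs and large degrees}

\begin{lemma}\label{structure}
Let $\Delta=d+d^{2/3}$, and let $W$ be the set of vertices of degree greater than $\Delta$. With high probability:
\begin{enumerate}[(a)]
\item each vertex lies in at most one triangle, any two vertices have at most two common neighbors, and at most $n/d$ vertices lie in triangles;
\item every set of $s\le n/d^3$ vertices spans at most $2s$ edges;
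\item $\sum_{v\in W}\deg v\le n/(2d^3)$, and the edges meeting $W$ can be oriented so that all out-degrees are at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the regular graph we use the configuration model, which is simple with probability bounded away from zero for fixed $d$ (see \cite{Bol}). Both there and in $G(n,d/n)$, any $m\le dn/4$ given pairs of vertices are all joined with probability at most $(2d/n)^m$.

It follows that the expected number of triangles is $O_d(1)$. Also, the expected number of subgraphs on at most five vertices with more edges than vertices is $O_d(1/n)$. This gives (a). The expected number of $s$-sets spanning at least $2s$ edges is at most
$$
\Big(\frac{en}s\Big)^s\Big(\frac{es}4\Big)^{2s}\Big(\frac{2d}n\Big)^{2s}=\Big(\frac{e^3d^2s}{4n}\Big)^s .
$$
The sum of these terms over $1\le s\le n/d^3$ tends to zero, which gives (b).

In the regular case $W$ is empty. In $G(n,d/n)$, the average degree and the proportion of vertices of each given degree converge in probability to their values for a Poisson variable $X$ with mean $d$. Hence $n^{-1}\sum_{v\in W}\deg v$ converges in probability to $\E X\ind_{\{X>\Delta\}}$, which is less than $1/(4d^3)$ by Chernoff's bound. So the edges meeting $W$ cover at most $n/d^3$ vertices. By (b) and Hall's theorem, each of these edges can be assigned to one of its endpoints so that no vertex receives more than two. Orient each edge away from that endpoint.
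\end{proof}

\subsection{The bilinear form on sparse vectors}

We use the following tail bound. Let $Q$ be a symmetric matrix with entries in $[0,1]$, and put $f_Q=\sum_{i,j}Q_{ij}A_{ij}$ and $\sigma^2=\sum_{i,j}Q_{ij}^2\E A_{ij}$. Then for all $s>0$,
\begin{equation}\label{bern}
\P\big\{|f_Q-\E f_Q|\ge\gamma_n\E f_Q+s\big\}\le2\exp\Big(-\frac{cs^2}{\sigma^2+s}\Big),
\end{equation}
where $\gamma_n=O(d/n)$. For $G(n,d/n)$ this is Bernstein's inequality, with $\gamma_n=0$. For the uniform regular graph it is the Bernstein form of the uniform tails property proved by Cook, Goldstein and Johnson \cite[Section~5]{CGJ}.

\begin{lemma}\label{bilinear}
With high probability, for every integer $t\ge1$ and all $y,z\in\R^n$ having at most $t$ non-zero coordinates each,
\begin{equation}\label{eq:bil}
|\langle y,Mz\rangle|\lesssim t\,\|z\|_\infty\Big(\sqrt{\frac{d\ln d}n}\,\|y\|_2+\ln d\,\|y\|_\infty\Big).
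\end{equation}
\end{lemma}

\begin{proof}
We may assume that $t\le n$ and $\|y\|_\infty=\|z\|_\infty=1$. If $t\le n/(2d^3)$, apply Lemma~\ref{structure}(b) to the union of the two supports. This gives $|\langle y,Mz\rangle|\le8t+dt^2/n\le9t$.

Now let $t>n/(2d^3)$. Fix $t$-element sets $I,I'$ and an integer $\rho^2\in[1,t]$, and put
$$
K=\{y\in\R^I:\ \|y\|_\infty\le1,\ \|y\|_2\le\rho\}.
$$
By the volume argument there is a set $\NN\subset K$ with $|\NN|\le5^t$ and $K\subset\NN+\frac12K$. The supremum of $|\langle y,Mz\rangle|$ over $y\in K$ and $z\in[-1,1]^{I'}$ is therefore at most twice the maximum over $y\in\NN$ and $z\in\{\pm1\}^{I'}$.

For such a pair, $\langle y,Az\rangle=f_{Q^+}-f_{Q^-}$, where $Q^\pm_{ij}=\frac12\big((y_iz_j)_\pm+(y_jz_i)_\pm\big)$. Both matrices satisfy $\sigma^2\le2d\rho^2t/n$ and $\gamma_n\E f_{Q^\pm}\le2\gamma_ndt\le t$. Since the diagonal of $A$ is zero and $\E A_{ij}$ equals $d/n$ or $d/(n-1)$ for $i\ne j$, we also have $|\E\langle y,Mz\rangle|\le t$. Hence, by \eqref{bern}, for any $C_1\ge1$,
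$$
|\langle y,Mz\rangle|\le3t+2C_1t\Big(\rho\sqrt{\frac{d\ln d}n}+\ln d\Big)
$$
with probability at least $1-4\exp(-cC_1t\ln d)$.

The number of choices of $I,I',\rho,y,z$ is at most $(en/t)^{2t}\,t\,10^t\le\exp(Ct\ln d)$. Take $C_1$ large and apply the union bound, also over $t>n/(2d^3)$. The total failure probability tends to zero. For a given $y$, choosing $\rho^2=\lceil\|y\|_2^2\rceil\le2\|y\|_2^2$ yields \eqref{eq:bil}.
\end{proof}

\subsection{Proof of Theorem~\ref{reg}}

We show that \eqref{eq:bil} implies the theorem deterministically. As in the Kahn--Szemer\'edi argument \cite{FKS} and its versions in \cite{FO,BL,Reb}, one part of the quadratic form is bounded by concentration and the other by the sparsity of the rows.

\medskip
\textbf{Step 1. The size of $U$.}
Let $U\ne\emptyset$ and $\delta=d|U|/n$. Apply \eqref{eq:bil} with $y=z=\ind_U$ and $t=|U|$. Since $\langle\ind_U,A\ind_U\rangle\le D|U|$, we get
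$$
\delta\le D+C\big(\sqrt{\delta\ln d}+\ln d\big).
$$
As $D\ge\ln d$, this implies $\delta\lesssim D$. So every row of $M_U$ has $L_1$-norm at most $D+\delta\lesssim D$.

\medskip
\textbf{Step 2. Levels.}
Let $x$ be a unit vector supported on $U$, and order its coordinates so that $|x_1|\ge|x_2|\ge\cdots$. For $0\le a\le\log_2|U|$, let $x^a$ be the restriction of $x$ to the indices $2^a\le i<2^{a+1}$. Put $\alpha_a=\|x^a\|_\infty$ and $X_a=2^{a/2}\alpha_a$. By monotonicity, $\sum_aX_a^2\le2$.

Choose an integer $r\ge0$ with $D/\ln d\le2^r\le2D/\ln d$. Let $b'=\max(b-r,0)$ and $y^b=x^b+2\sum_{b'\le a<b}x^a$. Then
$$
\langle x,Mx\rangle=\sum_b\langle y^b,Mx^b\rangle+2\sum_{b>a+r}\langle x^a,Mx^b\rangle .
$$

\medskip
\textbf{Step 3. Close levels.}
The vectors $y^b$ and $x^b$ have at most $2^{b+1}$ non-zero coordinates. Moreover, $\|y^b\|_2\le2$ and $\|y^b\|_\infty\le2\alpha_{b'}$. By \eqref{eq:bil},
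$$
|\langle y^b,Mx^b\rangle|\lesssim X_b\sqrt{\frac{2^bd\ln d}n}+2^{(b-b')/2}X_{b'}X_b\ln d .
$$
Since $2^b\le|U|$, the first terms sum to $O(\sqrt{\delta\ln d})$. The second terms sum to $O(2^{r/2}\ln d)$: use the Cauchy--Schwarz inequality for $b\ge r$ and a geometric series for $b<r$. Both bounds are $O(\sqrt{D\ln d})$.

\medskip
\textbf{Step 4. Distant levels.}
By Step 1,
$$
|\langle x^a,Mx^b\rangle|\lesssim D\,\|x^a\|_1\|x^b\|_\infty\le D\,2^{-(b-a)/2}X_aX_b .
$$
The sum over $b>a+r$ is $O(D2^{-r/2})=O(\sqrt{D\ln d})$.

Together, Steps 3 and 4 bound $\|M_U\|$. The eigenvalue bound follows because $A_U-M_U=\frac dnJ_U$ is positive semidefinite. \qed

\section{From regularized graphs to the dynamics}\label{sec:dyn}

In this section $G$ is a fixed finite graph with adjacency matrix $A$, and expectations are taken over $S\sim\mu_\lambda$. Let $\varphi_v(S)$ be the indicator that $v$ is free, that is, $S\cap N[v]=\emptyset$. Consider the generator
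$$
Lf(S)=\lambda\sum_v\varphi_v(S)\big(f(S+v)-f(S)\big)+\sum_{v\in S}\big(f(S-v)-f(S)\big).
$$
It is irreducible and reversible with respect to $\mu_\lambda$, and the transition matrix of Glauber dynamics is $I+L/((1+\lambda)n)$. Its Dirichlet form is
$$
\EE(f,g)=-\E fLg=\lambda\sum_v\E\varphi_v\big(f(S+v)-f(S)\big)\big(g(S+v)-g(S)\big).
$$
We write $\EE(f)=\EE(f,f)$. Our aim is the following criterion.

\begin{proposition}\label{criterion}
Let $0<\lambda\le10^{-3}$, $\Delta\ge3$ and $D=8\ln\Delta/\lambda$. Suppose that:
\begin{enumerate}
\item[(A)] each vertex of $G$ lies in at most one triangle, and any two vertices have at most two common neighbors;
\item[(B)] the edges meeting the set $W$ of vertices of degree greater than $\Delta$ can be oriented so that all out-degrees are at most $2$;
\item[(C)] $\lambda_{\min}(A_U)\ge-1/(4\lambda)$ whenever $G[U]$ has maximum degree at most $D$.
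\end{enumerate}
Then $\Var f\le4\,\EE(f)$ for every function $f$.
\end{proposition}

We need three lemmas. Fix $f$, and let $F_v(S)=f(S+v)-f(S)$ if $v$ is free and $F_v(S)=0$ otherwise. Write $F=(F_v)_v$, so that $\EE(f)=\lambda\E\|F\|_2^2$. For a vertex $u$ and a set $B$ disjoint from $N[u]$, define
$$
\DD_u(B)=\lambda\sum_{w\in B}\E\varphi_u\varphi_w\big(F_u(S+w)-F_u(S)\big)^2,
$$
and let $\DD_u$ be this quantity when $B$ is the whole complement of $N[u]$.

The first lemma is a known identity of Bochner type \cite{BCDP,KKO,GJMPPS}. We include the proof because we need the exact form of its last term.

\begin{lemma}\label{bochner}
We have
$$
\frac1\lambda\E(Lf)^2=(1+\lambda)\E\|F\|_2^2+\lambda\E\langle F,AF\rangle+\sum_u\DD_u .
$$
\end{lemma}

\begin{proof}
We start from
\begin{equation}\label{start}
\E(Lf)^2=\EE(f,-Lf)=\lambda\sum_u\E F_u(S)\big(Lf(S)-Lf(S+u)\big).
\end{equation}
Note that $Lf(S)=\lambda\sum_wF_w(S)-\sum_{w\in S}F_w(S-w)$. Suppose that $u$ is free in $S$. Then $F_w(S+u)=0$ for $w\in N[u]$. If $w\notin N[u]$ is not free in $S$, then $F_w(S)=F_w(S+u)=0$. If $w\notin N[u]$ is free in $S$, the symmetry of second differences gives
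$$
F_w(S+u)-F_w(S)=F_u(S+w)-F_u(S).
$$
Similarly, $F_w(S-w+u)-F_w(S-w)=F_u(S)-F_u(S-w)$ for $w\in S$. Therefore
$$
Lf(S)-Lf(S+u)=F_u(S)+\lambda\sum_{w\in N[u]}F_w(S)-L^{(u)}F_u(S),
$$
where $L^{(u)}$ is the generator for the graph $G-N[u]$. Conditioned on $u$ being free, $S$ follows the hard-core model on that graph. Hence $-\E\varphi_uF_uL^{(u)}F_u=\DD_u$. Substituting into \eqref{start} proves the lemma.
\end{proof}

The next lemma is the Hardy-type inequality, stated first for a graph without edges. It says that a function cannot concentrate on the empty set without having a large Dirichlet form.

\begin{lemma}\label{cube}
Let $0<\lambda\le1$, and consider the hard-core model on $Y$ isolated vertices. For every function $g$,
$$
\lambda Y\,\E g^2\ind_{\{S=\emptyset\}}\le5\,\EE(g)+10\,e^{-\lambda Y/4}\,\E g^2 .
$$
\end{lemma}

\begin{proof}
We may assume that $Y\ge1$. The vertices are occupied independently with probability $p=\lambda/(1+\lambda)$. Expand $g=\sum_T\hat g(T)\chi_T$ in the orthonormal basis
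$$
\chi_T(S)=\prod_{w\in T}\frac{\ind_{\{w\in S\}}-p}{\sqrt{p(1-p)}} .
$$
Then $\EE(g)=(1+\lambda)\sum_T|T|\,\hat g(T)^2$ and $\chi_T(\emptyset)^2=\lambda^{|T|}$. For any $\gamma>0$, the Cauchy--Schwarz inequality gives
$$
(1+\lambda)^{-Y}g(\emptyset)^2\le\big(\gamma\E g^2+\EE(g)\big)\sum_T\frac{(1+\lambda)^{-Y}\lambda^{|T|}}{\gamma+|T|} .
$$
The last sum equals $\E(\gamma+K)^{-1}$, where $K$ is binomial with parameters $Y$ and $p$. Take $\gamma=\lambda Y(1+\lambda)^{-Y}$. Then
$$
\E\frac1{\gamma+K}\le\frac{\P\{K=0\}}\gamma+\E\frac2{K+1}\le\frac1{\lambda Y}+\frac2{(Y+1)p}\le\frac5{\lambda Y}.
$$
It remains to note that $\gamma\le\lambda Ye^{-\lambda Y/2}\le2e^{-\lambda Y/4}$.
\end{proof}

\begin{lemma}\label{hardy}
Let $0<\lambda\le1$, and let $B$ be an independent set disjoint from $N[u]$. Let $Y(S)$ be the number of vertices of $B$ with no neighbor in $S$. Then for every $y\ge0$,
$$
\lambda\E\big[F_u^2\,Y\,\ind_{\{Y\ge y\}}\ind_{\{S\cap B=\emptyset\}}\big]\le5\,\DD_u(B)+10\,e^{-\lambda y/4}\,\E F_u^2 .
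$$
\end{lemma}

\begin{proof}
Condition on $S\setminus B$. This determines $\varphi_u$ and $Y$, and $S\cap B$ then follows the hard-core model on $Y$ isolated vertices. On the event $\{\varphi_u=1,\ Y\ge y\}$, apply Lemma~\ref{cube} to $F_u$ as a function of $S\cap B$, and take expectations. The conditional Dirichlet forms contribute at most $\DD_u(B)$.
\end{proof}

\subsection{Proof of Proposition~\ref{criterion}}\

\smallskip
\textbf{Step 1. Regularization of the free graph.}
Fix a state $S$, and let $m_v$ be the number of free neighbors of $v$. Define
$$
U=\{v\notin W:\ v\text{ is free and }m_v\le D\}.
$$
The graph $G[U]$ has maximum degree at most $D$. By (C),
\begin{equation}\label{light}
\lambda\sum_{u,v\in U}A_{uv}F_uF_v\ge-\tfrac14\|F\|_2^2 .
\end{equation}

\medskip
\textbf{Step 2. The deleted rows.}
Fix an orientation as in (B). Let $P(u)$ be the set of out-neighbors of $u$. Let $O(u)=N(u)\setminus W$ if $u\notin W$, and $O(u)=\emptyset$ otherwise. These two sets are disjoint, do not depend on $S$, and satisfy $|P(u)|\le2$ and $|O(u)|\le\Delta$.

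Consider an edge between two free vertices that is not contained in $U$. Either it meets $W$, or it avoids $W$ and has an endpoint with more than $D$ free neighbors. So we can name its endpoints $u$ and $v$ in such a way that either $v\in P(u)$, or $v\in O(u)$ and $m_v>D$. For this edge we use
$$
2\lambda|F_uF_v|\le\frac{F_v^2}{4m_v}+4\lambda^2m_vF_u^2 .
$$
Each $v$ belongs to at most $m_v$ such edges, so the first terms sum to at most $\frac14\|F\|_2^2$. Together with \eqref{light}, this gives
\begin{equation}\label{pointwise}
\lambda\langle F,AF\rangle\ge-\tfrac12\|F\|_2^2-\sum_uH_u,
\end{equation}
where
$$
H_u=4\lambda^2F_u^2\Big(\sum_{v\in P(u)}\varphi_vm_v+\sum_{v\in O(u)}\varphi_vm_v\ind_{\{m_v>D\}}\Big).
$$

\medskip
\textbf{Step 3. The cost of the deleted rows.}
Fix $u$. For $v\in N(u)$, let $B_v$ be the set of neighbors of $v$ that are different from $u$ and do not lie in a triangle with $v$. This set is independent and disjoint from $N[u]$. By (A), it omits at most three neighbors of $v$, and each vertex belongs to at most two of the sets $B_v$. Hence
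\begin{equation}\label{overlap}
\sum_{v\in N(u)}\DD_u(B_v)\le2\,\DD_u .
\end{equation}

Let $Y_v$ be the number of vertices of $B_v$ with no neighbor in $S$. If $v$ is free, then $S\cap B_v=\emptyset$ and $m_v\le Y_v+3$. If in addition $m_v>D$, then $Y_v\ge m_v/2\ge D/2$, because $D\ge6$. Therefore
\begin{align*}
H_u\le24\lambda^2F_u^2&+8\lambda^2\sum_{v\in P(u)}F_u^2\,Y_v\,\ind_{\{S\cap B_v=\emptyset\}}\\
&+8\lambda^2\sum_{v\in O(u)}F_u^2\,Y_v\,\ind_{\{Y_v\ge D/2\}}\ind_{\{S\cap B_v=\emptyset\}} .
\end{align*}
Apply Lemma~\ref{hardy} with $y=0$ in the first sum and $y=D/2$ in the second. Using \eqref{overlap} and $\Delta e^{-\lambda D/8}=1$, we obtain
\begin{align}
\E H_u&\le24\lambda^2\E F_u^2+8\lambda\big(10\,\DD_u+20\,\E F_u^2+10\,\E F_u^2\big)\notag\\
&\le\DD_u+\tfrac14\E F_u^2,\label{cost}
\end{align}
where the last step uses $\lambda\le10^{-3}$.

\medskip
\textbf{Step 4. Conclusion.}
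Insert \eqref{pointwise} and \eqref{cost} into Lemma~\ref{bochner}. The terms $\DD_u$ cancel, and we get
$$
\E(Lf)^2\ge\tfrac14\lambda\E\|F\|_2^2=\tfrac14\EE(f).
$$
For an eigenfunction of $-L$ with eigenvalue $\theta>0$, this reads $\theta^2\ge\theta/4$. So the spectral gap of $L$ is at least $1/4$, which is the claim. \qed

\section{Proof of Theorem~\ref{main}}\label{sec:main}

Fix a graph $G$ satisfying the conclusions of Lemma~\ref{structure} and Theorem~\ref{reg}. Put $\Delta=d+d^{2/3}$ and $c=\min\{10^{-3},(16C_0)^{-2}\}$, and let $\lambda\le\lambda_0=c/\ln^2d$.

Conditions (A) and (B) of Proposition~\ref{criterion} hold by Lemma~\ref{structure}. The number $D=8\ln\Delta/\lambda$ lies between $\ln d$ and $16\ln d/\lambda$, so
$$
C_0\sqrt{D\ln d}\le\frac{4C_0\ln d}{\sqrt\lambda}\le\frac1{4\lambda}.
$$
Thus (C) follows from Theorem~\ref{reg}. All three conditions pass to induced subgraphs, so $\Var f\le4\EE(f)$ holds on $G$ and on each of its induced subgraphs. Let $q_v=\mu_\lambda\{v\in S\}=\lambda\E\varphi_v$. For linear functions we obtain, on each of these graphs,
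\begin{equation}\label{var}
\Var\sum_{v\in S}a_v\le4\sum_va_v^2\,q_v .
\end{equation}

\subsection{Mixing time}

The transition matrix $P$ of Glauber dynamics has spectral gap at least $1/(4(1+\lambda)n)\ge1/(5n)$. It is an average of conditional expectations, so its eigenvalues are non-negative. The standard $L_2$ estimate (see \cite[Chapter~12]{LP}) gives
\begin{equation}\label{tv}
\|P^t(S_0,\cdot)-\mu_\lambda\|_{TV}\le\mu_\lambda(S_0)^{-1/2}e^{-t/(5n)} .
\end{equation}
Since $\mu_\lambda(S_0)\ge(\lambda/2)^n$, this proves (i).

For (ii) we use the following theorem of Chen, Liu and Vigoda \cite{CLV}. Consider the hard-core model on a graph of maximum degree $d$. Suppose that, under every feasible conditioning on the states of some of the vertices, all non-zero one-vertex marginals are at least $b$, and the correlation matrix of the occupation variables that remain random has largest eigenvalue at most $1+\eta$. Then $t_{\rm mix}(\eps)\le C(d,b,\eta)\,n\ln(n/\eps)$.

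Such a conditioning leaves the hard-core model on an induced subgraph. In the regular case its marginals satisfy $\lambda(1+\lambda)^{-d-1}\le q_v\le\lambda/(1+\lambda)$, so we may take $b=b(d,\lambda)$. In particular $q_v\le(1+\lambda)q_v(1-q_v)$, and \eqref{var} bounds the eigenvalues of the correlation matrix by $4(1+\lambda)\le5$. (This passage from a spectral gap to spectral independence appears in \cite{AJKPV}.) Part (ii) follows.

\subsection{Size of the independent set}

The variance bound in (iii) is \eqref{var} with $a_v=1$. For the mean we follow the occupancy argument of Davies, Jenssen, Perkins and Roberts \cite{DJPR}. Let $\lambda=\lambda_0$ and $p=\lambda/(1+\lambda)$. A vertex $u$ has no neighbor in $S$ with probability $q_u/p$.

Let $v$ be a vertex that lies in no triangle, and let $Y$ be the number of its neighbors that have no neighbor in $S$. Conditioning on $S\setminus N(v)$ and using Jensen's inequality, we get
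$$
q_v=p\,\E(1+\lambda)^{-Y}\ge p\,e^{-\lambda\E Y}=p\exp\Big(-(1+\lambda)\sum_{u\in N(v)}q_u\Big).
$$
These vertices form a fraction $\theta\ge1-1/d$ of all vertices. Let $\alpha=\E|S|/n$. By Lemma~\ref{structure}(c), $\sum_uq_u\deg u\le(\Delta\alpha+1)n$. Averaging over $v$ and using Jensen's inequality again,
$$
\alpha\ge\theta p\exp\big(-(1+\lambda)(\Delta\alpha+1)/\theta\big).
$$
Put $x=\alpha d$. If $x\ge\ln d$, there is nothing to prove. Otherwise, since $(1+\lambda)\Delta/(\theta d)\le1+2/\ln^2d$ for large $d$, the last inequality gives $x\ge\frac12\lambda d\,e^{-x-3}$. Taking logarithms,
$$
x\ge\ln(\lambda d)-\ln\ln d-4=\ln d-3\ln\ln d-\ln(1/c)-4 .
$$
This proves \eqref{kmax} and completes the proof of Theorem~\ref{main}. \qed

\section{Proof of Corollary~\ref{cor}}\label{sec:cor}

For any $\lambda$, the measure $\mu_\lambda$ conditioned on $|S|=k$ is uniform. So the point is to show that this event is not too rare for some admissible $\lambda$. Reductions of this kind were used by Davies and Perkins \cite{DP}. We keep the graph $G$ from Section~\ref{sec:main}.

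\begin{lemma}\label{local}
For every integer $1\le k\le k_{\max}$ there is $\lambda\in[1/n,\lambda_0]$ such that $\mu_\lambda\{|S|=k\}\ge c(d)/\sqrt n$, where $c(d)>0$.
\end{lemma}

\begin{proof}
Let $k_0=k_0(d)$ be large. Suppose first that $k<k_0$, and take $\lambda=1/n$. Then $Z(\lambda)\le e$. Since $G$ has $O_d(n)$ edges, it has $(1-o(1))n^k/k!$ independent sets of size $k$. The claim follows.

Now let $k\ge k_0$. By \eqref{kmax} and continuity, $\E|S|=k$ for some $\lambda\le\lambda_0$. Since $\E|S|\le\lambda n$, we have $\lambda\ge1/n$. By Lemma~\ref{structure}(c), every subgraph of $G[W]$ has average degree at most $4$, so $G$ can be properly colored with $\chi\le\Delta+6$ colors. Choose a color class $B$ with $a:=\E|S\cap B|\ge k/\chi$.

Given $S\setminus B$, the variable $|S\cap B|$ is binomial with success probability $p=\lambda/(1+\lambda)\le1/2$. Denote its conditional mean by $m$. Conditional expectation does not increase variance, so \eqref{var} gives
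$$
\Var m\le4a\quad\text{and}\quad\Var\big(|S\setminus B|+m\big)\le4k .
$$
By Chebyshev's inequality, if $k_0\ge64\chi$, then with probability at least $1/2$,
$$
m\ge\frac k{2\chi}\quad\text{and}\quad\big|k-|S\setminus B|-m\big|\le4\sqrt k\le4\sqrt{2\chi m}.
$$
On this event, for $k_0$ large enough, the local limit theorem for the binomial distribution shows that $|S\cap B|=k-|S\setminus B|$ with conditional probability at least $c(d)/\sqrt m\ge c(d)/\sqrt n$.
\end{proof}

Let $\lambda$ be given by the lemma. The smallest fugacity used by Algorithm~1 is at most $1/n$, so $\lambda_j\le\lambda\le(1+1/n)\lambda_j$ for some admissible $j$. For this $j$ we have $\mu_{\lambda_j}(S)\ge\mu_\lambda(S)/e$ for every $S$.

Suppose for a moment that Step 2b returned exact samples from $\mu_{\lambda_j}$. Then each round would succeed with probability at least $c(d)/(n^{3/2}\ln n)\ge n^{-2}$, after adjusting $c(d)$. All $R$ rounds would fail with probability at most $\eps/2$, and a successful output would be exactly uniform.

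Finally, $\mu_{\lambda_j}(\emptyset)\ge e^{-n}$. By \eqref{tv}, each actual run of Step 2b is within distance $\eps/(2R)$ of an exact sample. Replacing the exact samples by the actual ones therefore adds at most $\eps/2$ to the total variation error. \qed

\section{Discussion}\label{sec:disc}

\subsection*{Other graphs}
Proposition~\ref{criterion} is deterministic, and it involves the degrees only through $\ln\Delta$. Note that the trivial bound $\lambda_{\min}(A_U)\ge-D$ misses condition (C) by a factor of just $32\ln\Delta$. The randomness of the graph is needed mainly to gain this logarithm. It would be interesting to find explicit graphs of large degree for which (C) holds with $\lambda=\Delta^{-o(1)}$.

\subsection*{Dependence on $n$}
The spectral gap in Theorem~\ref{main}(i) has the optimal order $1/n$ in both models, although $G(n,d/n)$ has unbounded degrees. Our mixing time bound for $G(n,d/n)$ is quadratic, because the theorem of \cite{CLV} requires bounded degrees. We expect the true mixing time to be $n^{1+o(1)}$.

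\subsection*{Dependence on $d$}
The two logarithms in $\lambda_0=c/\ln^2d$ have different sources. One comes from the typical number $(\ln d)/\lambda$ of free neighbors of a free vertex. The other is the cost of the union bound over supports in Lemma~\ref{bilinear}. They affect only the second-order term in \eqref{kmax}. A natural candidate for the exact threshold is the reconstruction threshold on the $d$-regular tree, which lies at fugacity $(\ln d)^{2+o(1)}$ \cite{BST}. Our argument does not reach it. In particular, it does not cover the uniform measure on all independent sets, and we leave this case as a conjecture.

\begin{conjecture}
For all large enough $d$, with high probability Glauber dynamics with $\lambda=1$ mixes in polynomial time on $G(n,d/n)$ and on the random $d$-regular graph.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{AJKPV} N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong, \emph{Universality of spectral independence with applications to fast mixing in spin glasses}, SODA 2024.

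\bibitem{BGGS} I. Bez\'akov\'a, A. Galanis, L. A. Goldberg, D. \v{S}tefankovi\v{c}, \emph{Fast sampling via spectral independence beyond bounded-degree graphs}, ICALP 2022.

\bibitem{BST} N. Bhatnagar, A. Sly, P. Tetali, \emph{Decay of correlations for the hardcore model on the $d$-regular random graph}, Electron. J. Probab. 21 (2016).

\bibitem{BL} Y. Bilu, N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006).

\bibitem{Bol} B. Bollob\'as, \emph{Random graphs}, 2nd ed., Cambridge University Press, 2001.

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

\bibitem{CCCYZ} X. Chen, Z. Chen, Z. Chen, Y. Yin, X. Zhang, \emph{Rapid mixing on random regular graphs beyond uniqueness}, FOCS 2025.

\bibitem{CLV} Z. Chen, K. Liu, E. Vigoda, \emph{Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion}, STOC 2021.

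\bibitem{CE} A. Coja-Oghlan, C. Efthymiou, \emph{On independent sets in random graphs}, Random Structures Algorithms 47 (2015).

\bibitem{CGJ} N. Cook, L. Goldstein, T. Johnson, \emph{Size biased couplings and the spectral gap for random regular graphs}, Ann. Probab. 46 (2018).

\bibitem{DJPR} E. Davies, M. Jenssen, W. Perkins, B. Roberts, \emph{On the average size of independent sets in triangle-free graphs}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem{DP} E. Davies, W. Perkins, \emph{Approximately counting independent sets of a given size in bounded-degree graphs}, SIAM J. Comput. 52 (2023).

\bibitem{EF} C. Efthymiou, W. Feng, \emph{On the mixing time of Glauber dynamics for the hard-core and related models on $G(n,d/n)$}, ICALP 2023.

\bibitem{EHSV} C. Efthymiou, T. P. Hayes, D. \v{S}tefankovi\v{c}, E. Vigoda, \emph{Optimal mixing via tensorization for random independent sets on arbitrary trees}, RANDOM 2023.

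\bibitem{FO} U. Feige, E. Ofek, \emph{Spectral techniques applied to sparse random graphs}, Random Structures Algorithms 27 (2005).

\bibitem{FKS} J. Friedman, J. Kahn, E. Szemer\'edi, \emph{On the second eigenvalue in random regular graphs}, STOC 1989.

\bibitem{Frieze} A. Frieze, \emph{On the independence number of random graphs}, Discrete Math. 81 (1990).

\bibitem{FL} A. Frieze, T. {\L}uczak, \emph{On the independence and chromatic numbers of random regular graphs}, J. Combin. Theory Ser. B 54 (1992).

\bibitem{GS} D. Gamarnik, M. Sudan, \emph{Limits of local algorithms over sparse random graphs}, Ann. Probab. 45 (2017).

\bibitem{GJMPPS} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller, \emph{A simple proof of rapid mixing on random regular graphs beyond uniqueness}, preprint, 2026.

\bibitem{KKO} Y. Kondratiev, T. Kuna, N. Ohlerich, \emph{Spectral gap for Glauber type dynamics for a special class of potentials}, Electron. J. Probab. 18 (2013).

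\bibitem{LLV} C. M. Le, E. Levina, R. Vershynin, \emph{Concentration and regularization of random graphs}, Random Structures Algorithms 51 (2017).

\bibitem{LP} D. A. Levin, Y. Peres, \emph{Markov chains and mixing times}, 2nd ed., American Mathematical Society, 2017.

\bibitem{LMRW} K. Liu, S. Mohanty, A. Rajaraman, D. X. Wu, \emph{Fast mixing in sparse random Ising models}, FOCS 2024.

\bibitem{RVir} M. Rahman, B. Vir\'ag, \emph{Local algorithms for independent sets are half-optimal}, Ann. Probab. 45 (2017).

\bibitem{Reb} E. Rebrova, \emph{Constructive regularization of the random matrix norm}, J. Theoret. Probab. 33 (2020).

\bibitem{RV} E. Rebrova, R. Vershynin, \emph{Norms of random matrices: local and global problems}, Adv. Math. 324 (2018).

\bibitem{Sly} A. Sly, \emph{Computational transition at the uniqueness threshold}, FOCS 2010.

\bibitem{SS} A. Sly, N. Sun, \emph{Counting in two-spin models on $d$-regular graphs}, Ann. Probab. 42 (2014).

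\bibitem{Weitz} D. Weitz, \emph{Counting independent sets up to the tree threshold}, STOC 2006.

\end{thebibliography}

\end{document}
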